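\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{a4,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
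\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Percolation and phase separation for continuum Bose mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A symmetric Bose mixture consists of $q\ge2$ species of bosons in $\R^d$, with a pair potential $v$ between like particles and $v+w$ between unlike ones. When $w$ is repulsive, the mixture is expected to separate into its components at low temperature. We prove this in the thermodynamic limit, for every $d\ge2$ and every positive chemical potential. The potentials have finite range, they may have hard cores, and $w$ may be arbitrarily weak. In particular, hard sphere bosons whose unlike diameter exceeds their like diameter demix at every density below close packing. The proof shows that a random cluster model on Feynman paths percolates. It combines a comparison with a Poisson process, uniform in the temperature, with a local modification inside a protective layer.
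\end{abstract}

\section{Introduction}
We study a gas of $q$ species of bosons of equal mass in the continuum, with Hamiltonian
\begin{equation}\label{eq:H}
H=-\frac12\sum_i\Delta_i+\sum_{i<j}\Big(v(x_i-x_j)+\1_{\sigma_i\ne\sigma_j}\,w(x_i-x_j)\Big).
\end{equation}
Here $\sigma_i\in\{1,\dots,q\}$ is the species, or colour, of the particle $i$, and $w\ge0$ is an extra repulsion between different colours. We prove that at low positive temperature this gas has $q$ coexisting phases, each made almost entirely of one colour.

The immiscibility of Bose mixtures is a standard prediction of mean-field theory: two species should separate when their scattering lengths satisfy $a_{12}^2>a_{11}a_{22}$, see \cite{AC,Tim} and \cite[Chapter 21]{PS}. For a symmetric mixture this means that any excess repulsion should be enough. The rigorous works \cite{MNO,Oli} on Bose mixtures deal with ground states and assume the opposite inequality. To our knowledge, it has remained open to derive phase separation from \eqref{eq:H} at positive temperature in the thermodynamic limit.

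For classical particles, demixing was established by Ruelle \cite{Ru71} for the Widom-Rowlinson model. Proofs by a Fortuin-Kasteleyn representation were given in \cite{CCK} and, for continuum Potts models whose background repulsion is weak enough or short enough, in \cite{GH}. The closest quantum results are those of Cassandro and Picco \cite{CP} and Ioffe \cite{Iof} on the quantum Widom-Rowlinson model, the latter also by a random cluster method. They concern Boltzmann statistics, large activities, and no interaction between like particles. Boltzmann statistics is also assumed in the liquid-vapour transition of \cite{BKMP}. On the lattice, an analogue of our result is Kennedy's theorem \cite{Ken} on the Heisenberg ferromagnet with arbitrarily small anisotropy.

With Bose statistics the particles are chained into Feynman cycles of unbounded length, which cannot be treated as the bounded marks of a point process. Even the DLR description of these paths at all activities is recent \cite{BDM}. A proof of Bose-Einstein condensation for one species of dilute hard spheres has been announced in \cite{OAI}. That is a different transition, and we use neither condensation nor diluteness.

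Our starting point is the method of Houdebert \cite{Hou} for the continuum random cluster model. In that model one new ball may join arbitrarily many components, which rules out a direct stochastic domination. Houdebert surrounds a box with a protective layer. If the layer is not crowded, a change in the box has a controlled effect on the number of components, and crowded layers are unlikely by comparison with a Poisson process. A coarse-graining then gives percolation, and the Fortuin-Kasteleyn representation gives a phase transition.

We carry out this scheme in space and imaginary time, which requires two further steps. The first is a comparison with a Poisson process whose constants do not depend on the temperature, Proposition \ref{prop:ruelle}. It is a bound of the type introduced by Ruelle \cite{Ru70} and studied for bosons at fixed temperature by Park \cite{Park}. The second is needed because $w$ is weak, so that a local modification joins two components only with a small probability. We use the length of the time interval to repeat the attempt, in the manner of the sprinkling argument of Benjamini and Tassion \cite{BT}.

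Section \ref{sec:not} defines the mixture and its random cluster model. Section \ref{sec:res} states the percolation theorem and deduces phase separation from it. The Poisson comparison is obtained in Section \ref{sec:poisson}, and the percolation theorem is proved in Section \ref{sec:perco}. Section \ref{sec:annex} contains a lemma on lattice connectivity and the passage to fixed density.

\section{Notations and definitions}\label{sec:not}
\subsection{State space and reference measures}
Fix integers $d\ge2$ and $q\ge2$. For a large integer $L$, let $\Lambda=(\R/L\Z)^d$, with distance $|x-y|$. A \emph{unit cube} is a closed cube of side $1$ with integer vertices. A set $S$ of unit cubes is identified with its union, and $|S|$ is its cardinality. For a cube $Q$, we write $jQ$ for the concentric closed cube with a side $j$ times longer. Let $W^t_{x,y}$ be the Brownian bridge measure on $\Lambda$, with total mass $e^{t\Delta/2}(x,y)$. The increments and the diameter of a path are those of its lift to $\R^d$.

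A \emph{configuration} $\omega$ consists of an integer $N\ge0$, a permutation $\pi$ of $\{1,\dots,N\}$, and paths $\omega_1,\dots,\omega_N:[0,\beta]\to\Lambda$, called \emph{lines}, with $\omega_i(\beta)=\omega_{\pi(i)}(0)$. The reference measure is
\[
\mathfrak m(d\omega)=\sum_{N\ge0}\frac1{N!}\sum_\pi\int_{\Lambda^N}dx\,\prod_{i=1}^NW^\beta_{x_i,x_{\pi(i)}}(d\omega_i).
\]
A \emph{colouring} of $\omega$ is a map $\sigma:\{1,\dots,N\}\to\{1,\dots,q\}$ with $\sigma\circ\pi=\sigma$.

We always take $\beta\ge2$ and write $\beta=n\tau$ with $n$ even and $\tau\in[1,2]$. For $0\le k<n$, the \emph{slab} $k$ is the time interval $[k\tau,(k+1)\tau]$. A \emph{leg} is a path $\gamma:[0,\tau]\to\Lambda$. Each line has one leg in each slab, and $\eta_k$ denotes the set of coloured legs in the slab $k$. For a finite set $\eta$ of coloured legs, $\eta_S$ is the set of those which meet $S$.

Let $\nu$ be the measure on coloured legs given by the counting measure on the colour, the Lebesgue measure on the starting point, and Brownian increments. Let $\Pi$ be the Poisson process of intensity $\nu$. For a translation invariant function $\varphi\ge0$ of a leg, integrating over the starting point gives
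\begin{equation}\label{eq:nu}
\int\1_{\gamma\text{ meets }S}\,\varphi\,d\nu\le q|S|\;\mathbf E\big[(1+\diam\gamma)^d\varphi(\gamma)\big],
\end{equation}
where $\mathbf E$ refers to a Brownian motion. In particular $\nu(\gamma\text{ meets }S)\le C|S|$.

\subsection{Interaction}
Let $0\le a<a'\le b$ and $w_0>0$. The potentials $v,w:\R^d\to(-\infty,+\infty]$ are measurable, even, and vanish for $|x|>b$. We assume that $v$ is bounded on $\{|x|\ge a+g\}$ for every $g>0$, and that
\[
w\ge0\ \text{ everywhere},\qquad w(x)\ge w_0\ \text{ for }|x|\le a'.
\]
Both $w_0$ and $a'-a$ may be arbitrarily small. We consider the two following cases.
\begin{enumerate}
\item[(C1)] Soft core: $a=0$, $v\ge0$, and $v$ is bounded below by a positive constant near $0$.
\item[(C2)] Hard core: $a>0$, $v=+\infty$ on $\{|x|\le a\}$, and $v$ is bounded below.
\end{enumerate}
Hard spheres with like diameter $a$ and unlike diameter $a'$ belong to the case (C2).

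For chemical potentials $\bmu=(\mu_1,\dots,\mu_q)$, the energy of a set $\eta$ of coloured legs is
\[
U(\eta)=\sum_{\{\gamma,\gamma'\}\subset\eta}\int_0^\tau\big(v+\1_{\sigma_\gamma\ne\sigma_{\gamma'}}w\big)\big(\gamma(t)-\gamma'(t)\big)\,dt-\tau\sum_{\gamma\in\eta}\mu_{\sigma_\gamma},
\]
where the first sum is over pairs of distinct legs. The grand canonical partition function of \eqref{eq:H} with Bose statistics is given by the Feynman-Kac formula \cite{Gin}, which for singular potentials we take as the definition:
\[
Z_L(\bmu)=\int\sum_\sigma\exp\Big(-\sum_{k=0}^{n-1}U(\eta_k)\Big)\mathfrak m(d\omega).
\]
Let $\tP$ be the associated probability measure on coloured configurations, and $\tE$ its expectation. Keeping only the configurations whose lines stay in $(0,L)^d$ gives the Dirichlet partition function $Z^D_L$. The \emph{pressure}
\[
p(\beta,\bmu)=\lim_{L\to\infty}\frac{\log Z_L^D(\bmu)}{\beta L^d}
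\]
exists by superadditivity and is convex in $\bmu$, see \cite[Section 3.5]{Ru69}. It is finite by Lemma \ref{lem:HS}, and by Corollary \ref{cor:bc} one may replace $Z^D_L$ by $Z_L$.

\subsection{Random cluster model of the mixture}
Suppose that $\bmu=(\mu,\dots,\mu)$. An \emph{edge} is a pair $e=(k,\{i,j\})$ made of a slab and two distinct lines. Set
\[
w_e=\int_{k\tau}^{(k+1)\tau}w(\omega_i(t)-\omega_j(t))\,dt,\qquad
V(\omega)=\sum_{i<j}\int_0^\beta v(\omega_i(t)-\omega_j(t))\,dt .
\]
Given a set $\cE$ of edges, called \emph{open}, join each $i$ to $\pi(i)$, and join $i$ to $j$ whenever some $(k,\{i,j\})$ is open. The components of this graph are the \emph{clusters}. Let $N_{cc}$ be their number, and $N_{\max}$ the number of lines in a largest one.

\begin{definition}
The random cluster model of the mixture is the measure
\[
P(d\omega,\cE)=\frac{q^{N_{cc}}\,e^{\beta\mu N-V(\omega)}}{Z_L(\bmu)}\prod_{e\in\cE}(1-e^{-w_e})\prod_{e\notin\cE}e^{-w_e}\;\mathfrak m(d\omega).
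\]
Its expectation is denoted by $\E$.
\end{definition}

Writing $\exp(-w_e\1_{\sigma_i\ne\sigma_j})=e^{-w_e}+(1-e^{-w_e})\1_{\sigma_i=\sigma_j}$ and expanding the product over the edges, we obtain the Fortuin-Kasteleyn representation, as in \cite{GH}.

\begin{proposition}\label{prop:FK}
The measure $P$ is a probability measure. If its clusters receive independent uniform colours, the coloured configuration has the law $\tP$.
\end{proposition}

\section{Results}\label{sec:res}
\subsection{Percolation result}
At low temperature, one cluster contains nearly all the particles.

\begin{theorem}\label{thm:perco}
Assume (C1) or (C2), and let $0<\underline\mu\le\overline\mu<\infty$. There exists $\rho_0>0$ with the following property. For every $\alpha>0$ there are $\beta_0<\infty$ and an integer $\ell$ such that, for $\beta\ge\beta_0$, $\mu\in[\underline\mu,\overline\mu]$ and every large multiple $L$ of $\ell$,
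\[
\E[N_{\max}]\ge\rho_0L^d\qquad\text{and}\qquad\E[N-N_{\max}]\le\alpha L^d .
\]
\end{theorem}

The proof occupies Sections \ref{sec:poisson} and \ref{sec:perco}.

\subsection{Phase separation for the Bose mixture}
The equilibrium values of the vector of the $q$ densities are the subgradients of $p(\beta,\cdot)$. A first order phase transition occurs where there are several of them.

\begin{theorem}\label{thm:sep}
In the setting of Theorem \ref{thm:perco}, let $\beta\ge\beta_0$ and $\mu\in[\underline\mu,\overline\mu]$. There exist $\rho_-\in[0,\alpha]$ and $\rho_+\ge\rho_-+\rho_0$ such that the $q$ vectors
\[
(\rho_+,\rho_-,\dots,\rho_-),\ \dots,\ (\rho_-,\dots,\rho_-,\rho_+)
\]
are subgradients of $p(\beta,\cdot)$ at $(\mu,\dots,\mu)$. In particular, for every $\mu>0$ and every large $\beta$, the pressure is not differentiable at this point.
\end{theorem}

\begin{proof}
By \eqref{eq:expN} below, $\E[N]/L^d$ is bounded. Take a sequence of multiples of $\ell$ along which $\E[N_{\max}]/L^d\to\theta\ge\rho_0$ and $\E[N-N_{\max}]/L^d\to\theta'\le\alpha$. Let $h\in\R^q$ and $\bar h=(h_1+\dots+h_q)/q$. In Proposition \ref{prop:FK}, the largest cluster (ties being broken by the labels) has the colour $1$ with probability $1/q$, independently of $(\omega,\cE)$ and of the other colours. Conditioning on this event and using Jensen's inequality,
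\[
\frac{Z_L(\bmu+h)}{Z_L(\bmu)}=\tE\Big[e^{\beta\sum_ih_{\sigma_i}}\Big]\ge\frac1q\exp\Big(\beta h_1\E[N_{\max}]+\beta\bar h\,\E[N-N_{\max}]\Big).
\]
By Corollary \ref{cor:bc}, $p(\beta,\bmu+h)\ge p(\beta,\bmu)+\theta h_1+\theta'\bar h$. This is the claim for the first vector, with $\rho_-=\theta'/q$ and $\rho_+=\theta+\rho_-$. The others follow by symmetry.
\end{proof}

For repulsive potentials the total density can be prescribed. Let $\rho_{cp}$ be the maximal number density of a packing of balls of diameter $a$, with $\rho_{cp}=\infty$ if $a=0$.

\begin{corollary}\label{cor:density}
Assume in addition that $v\ge0$. Let $0<\rho<\rho_{cp}$ and $\alpha>0$. For every large $\beta$ there exists $\mu>0$ for which the conclusion of Theorem \ref{thm:sep} holds with $\rho_++(q-1)\rho_-=\rho$.
\end{corollary}

The corollary is proved in Section \ref{sec:annex}. It implies that at total density $\rho$ the free energy, which is the Legendre transform of $p$, does not depend on the composition as long as each species has density at least $\alpha$.

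\begin{remark}
For symmetric hard spheres, our assumption $a'>a$ is exactly the predicted condition $a_{12}^2>a_{11}a_{22}$. For other potentials the proof needs the pointwise inequality $w\ge0$, and not only an inequality between scattering lengths. It also needs the symmetry between the species. We make no claim about the true size of the critical temperature.
\end{remark}

\section{Comparison with a Poisson process}\label{sec:poisson}
In this section $\bmu$ is arbitrary. The constants depend on $d$, $q$, the potentials and an upper bound on the $\mu_\sigma$, but never on $\beta$ or $L$.

Let $\mathcal X$ be the space of finite subsets of $\Lambda\times\{1,\dots,q\}$, with the measure $dX=\sum_N\frac1{N!}dx_1\cdots dx_N$, the colours being summed. Thus $L^2(\mathcal X)$ is the bosonic Fock space. For a function $\Phi\ge0$ of a finite set of coloured legs, define the kernel
\[
T_\Phi(X,Y)=\sum_{\pi:X\to Y}\int\Phi\big(\{\gamma_x\}_{x\in X}\big)\prod_{x\in X}W^\tau_{x,\pi(x)}(d\gamma_x),
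\]
where the sum is over the bijections preserving the colours. For $F\ge0$ let $K_F=T_{Fe^{-U}}$, and let $K=K_1$. We write $\|\cdot\|_n$ for the Schatten norms, so that $\|\cdot\|_2$ is the $L^2$ norm of the kernel.

\begin{lemma}\label{lem:HS}
Let $S$ be a set of unit cubes, let $\lambda\ge1$, and let
$G(\eta)=\1_{\eta=\eta_S}\prod_{\gamma\in\eta}\lambda e^{\diam\gamma}$.
For every function $F\ge0$ of $\eta_S$,
\[
\|K_{FG}\|_2\le e^{C(\lambda)|S|}\,\Pi(F^4)^{1/4}.
\]
\end{lemma}

\begin{proof}
Partition $\Lambda$ into half-open cubes $A$ of side $1$, and let $n_A$ be the number of legs of $\eta$ ending in $A$. We first show that
\begin{equation}\label{eq:super}
2U(\eta)+\sum_{\gamma\in\eta}\diam\gamma\ge\sum_An_A\log n_A-C|\eta|.
\end{equation}
In the case (C2), if $U(\eta)<\infty$ then the legs are at distance at least $a$ at all times. So $n_A\le C$ and $U(\eta)\ge-C|\eta|$, which gives \eqref{eq:super}. In the case (C1) we drop the interactions between legs ending in different cubes. Let $u=n_A^{1/(d+1)}$. Either half of the legs ending in $A$ have diameter at least $u$, or half of them stay within distance $u$ of $A$. This neighbourhood is covered by $Cu^d$ sets so small that $v(x-y)\ge c$ for $x,y$ in the same set. In the second case the interaction is therefore at least $cn_A^2u^{-d}-Cn_A$. In both cases $A$ contributes at least $cn_A^{1+1/(d+1)}-Cn_A$, and \eqref{eq:super} follows.

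By the Gaussian tails of the heat kernel and of the Brownian bridge, $\int e^{3\diam\gamma}\,W^\tau_{x,y}(d\gamma)\le Ce^{-|x-y|}$. Let $n(y)$ be the number of points of $Y$ in the cube of $y$. Using \eqref{eq:super}, and then summing over all maps $X\to Y$ in place of the bijections, we get
\[
T_{G^2e^{-2U}}(X,Y)\le(C\lambda^2)^{|X|}\prod_{x\in X}\sum_{y\in Y}\frac{e^{-|x-y|}}{n(y)}\le C_1^{|X|},
\]
with $C_1=C_1(\lambda)$. The Cauchy-Schwarz inequality gives $K_{FG}(X,Y)^2\le C_1^{|X|}\,T_{F^2\1_{\eta=\eta_S}}(X,Y)$. Since $\iint T_\Phi\,dXdY=\sum_N\frac1{N!}\int\Phi\,d\nu^{\otimes N}$, we conclude with \eqref{eq:nu} that
\[
\|K_{FG}\|_2^2\le e^{\nu(\gamma\text{ meets }S)}\,\Pi\big(F^2C_1^{|\eta_S|}\big)\le e^{C(\lambda)|S|}\,\Pi(F^4)^{1/2}.\qedhere
\]
\end{proof}

Taking $S=\Lambda$, we see that $K_F$ is Hilbert-Schmidt whenever $F\le C^{|\eta|}$. The operator $K$ is symmetric, and cutting the lines into legs gives
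\begin{equation}\label{eq:Z}
Z_L=\Tr K^n=\|K\|_n^n\le\|K\|_2^n\le e^{CnL^d}.
\end{equation}
Define
\[
[F]=\|K_F\|_n/\|K\|_n,
\]
and write $[A]=[\1_A]$ for an event $A$. This quantity is subadditive and translation invariant. As $n$ is even, $\|T\|_n^n=\Tr(TT^*)^{n/2}$ is an increasing function of a non-negative kernel $T$. Denoting time reversal by $\eta\mapsto\check\eta$, we have
\begin{equation}\label{eq:dissem}
[F]^n=\tE\Big[\prod_{k\text{ even}}F(\eta_k)\prod_{k\text{ odd}}F(\check\eta_k)\Big].
\end{equation}
So $[F]$ increases with $F$, and by H\"older's inequality
\begin{equation}\label{eq:logconv}
\Big[\prod_jF_j^{t_j}\Big]\le\prod_j[F_j]^{t_j}\qquad\text{if }t_j\ge0\text{ and }\sum_jt_j\le1 .
\end{equation}
H\"older's inequality for traces gives the chessboard estimate in the time direction, compare \cite{FL}:
\begin{equation}\label{eq:chess}
\tE\Big[\prod_{k=0}^{n-1}F_k(\eta_k)\Big]=\frac{\Tr(K_{F_0}\cdots K_{F_{n-1}})}{\Tr K^n}\le\prod_{k=0}^{n-1}[F_k].
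\end{equation}

\begin{proposition}\label{prop:ruelle}
There is a constant $C$, independent of $\beta\ge2$ and $L$, such that for every set $S$ of unit cubes and every function $F\ge0$ of $\eta_S$,
\[
[F]\le e^{C|S|}\,\Pi(F^4)^{1/4}.
\]
\end{proposition}

\begin{proof}
We may assume $S\ne\emptyset$. The legs meeting $S$ cannot simply be deleted, because they belong to longer cycles. We move them to a second copy of the Fock space, using the localization isometry of \cite{DG,Lew}.

For a function $f\ge0$ on $\Lambda$ let $\Psi_f(\eta)=\exp\sum_{\gamma\in\eta}\big(f(\gamma(0))+f(\gamma(\tau))\big)$. For $0<\delta\le1/2$ take
\[
f(x)=\delta e^{-\dist(x,S)},\qquad\chi=(1-e^{-2f})^{1/2}\ge(f/2)^{1/2},
\]
and define $J:L^2(\mathcal X)\to L^2(\mathcal X)\otimes L^2(\mathcal X)$ by
\[
J\psi(X,Y)=\psi(X\cup Y)\prod_{x\in X}e^{-f(x)}\prod_{y\in Y}\chi(y).
\]
From the identity $\iint\phi(X,Y)\,dXdY=\int\sum_{Y\subset X}\phi(X\setminus Y,Y)\,dX$ and from $e^{-2f}+\chi^2=1$, we see that $J$ is an isometry. The same identity shows that $J^*(T_{\Phi_1}\otimes T_{\Phi_2})J=T_\Phi$, where
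\[
\Phi(\eta)=\sum_{\eta'\subset\eta}\frac{\Phi_1(\eta\setminus\eta')}{\Psi_f(\eta\setminus\eta')}\;\Phi_2(\eta')\prod_{\gamma\in\eta'}\chi(\gamma(0))\chi(\gamma(\tau)).
\]
We choose $\Phi_1=\Psi_f\1_{\eta_S=\emptyset}\,e^{-U}$ and $\Phi_2=FGe^{-U}$, and look at the term $\eta'=\eta_S$. A leg meeting $S$ satisfies $\chi(\gamma(0))\chi(\gamma(\tau))\ge\frac\delta2e^{-\diam\gamma}$. Moreover
\[
U(\eta)\ge U(\eta\setminus\eta_S)+U(\eta_S)-C_2|\eta_S|,
\]
by positivity in the case (C1), and because a particle has a bounded number of neighbours in the case (C2). With $\lambda=2e^{C_2}/\delta$ in the definition of $G$, we thus have $\Phi\ge Fe^{-U}$. Hence $\|K_F\|_n\le\|T_{\Phi_1}\|_n\|T_{\Phi_2}\|_n$. Since $\|\cdot\|_n\le\|\cdot\|_2$, Lemma \ref{lem:HS} gives
\begin{equation}\label{eq:split}
[F]\le\big[\Psi_f\1_{\eta_S=\emptyset}\big]\;e^{C(\delta)|S|}\,\Pi(F^4)^{1/4}.
\end{equation}

It remains to bound $[\Psi_f]$, and we do this with \eqref{eq:split} itself. Let
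\[
A_*=\max_{S\ne\emptyset}\frac{\log[\Psi_{\1_S}]}{|S|},
\]
which is non-negative and, the torus being finite, is finite. Let $S_j$ be the set of unit cubes at distance less than $j+1$ from $S$. Then $f\le\sum_{j\ge0}\delta e^{-j}\1_{S_j}$ and $|S_j|\le(2j+3)^d|S|$. By \eqref{eq:logconv}, for $\delta=\delta(d)$ small enough,
\[
\log[\Psi_f]\le A_*\,\delta\sum_{j\ge0}e^{-j}|S_j|\le\tfrac12A_*|S|.
\]
Now $F=\Psi_{\1_S}$ is a function of $\eta_S$ bounded by $e^{2|\eta_S|}$, so that $\Pi(F^4)\le e^{C|S|}$. For this $F$, \eqref{eq:split} yields $A_*\le A_*/2+C$. Therefore $A_*\le2C$, and the proposition follows from \eqref{eq:split}.
\end{proof}

Let $N_S$ be the number of lines starting in $S$. By \eqref{eq:chess} and Proposition \ref{prop:ruelle},
\begin{equation}\label{eq:expN}
\tE\big[e^{N_S}\big]\le e^{C|S|}.
\end{equation}

\begin{corollary}\label{cor:bc}
For every $\bmu$, $(\beta L^d)^{-1}\log Z_L(\bmu)\to p(\beta,\bmu)$ as $L\to\infty$.
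\end{corollary}

\begin{proof}
Apply \eqref{eq:split} with $F=1$ and with $S$ the set of unit cubes meeting the boundary of $(0,L)^d$. Since $\Psi_f\le e^{2\delta\tau|\eta|}$, formula \eqref{eq:dissem} gives
\[
Z_L^D(\bmu)\le Z_L(\bmu)\le Z_L^D\big(\bmu+(2\delta,\dots,2\delta)\big)\,e^{nC(\delta)L^{d-1}}.
\]
Let $L\to\infty$ and then $\delta\to0$, using that a finite convex function is continuous.
\end{proof}

\section{Proof of Theorem \ref{thm:perco}: percolation for large $\beta$}\label{sec:perco}
From now on $\bmu=(\mu,\dots,\mu)$ with $\mu\in[\underline\mu,\overline\mu]$, and the constants are uniform in this interval. By Proposition \ref{prop:FK}, the lines have the same law under $P$ and $\tP$. We work on two scales. On the scale of \emph{cells}, we show that two neighbouring clusters can usually be joined at a bounded cost. On the much larger scale of \emph{blocks}, we deduce that all the clusters are joined with high probability.

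The legs entering a box may be arbitrarily unfavourable, so that our estimates are not uniform in the boundary condition. We therefore replace the Bernoulli domination used in \cite{Hou} by the following notion. A family of events $(A_u)$, indexed by the cubes of a grid, is \emph{$\varepsilon$-rare} for $P$ if
\[
P\Big(\bigcap_{u\in\cT}A_u\Big)\le\varepsilon^{|\cT|}\qquad\text{for every set of indices }\cT .
\]
Rare families for $[\,\cdot\,]$ are defined in the same way. Two facts hold in both cases. First, the union of $j$ families which are $\varepsilon$-rare is $j\varepsilon^{1/j}$-rare, by the pigeonhole principle. Second, if the bound holds whenever the elements of $\cT$ are at least $j$ grid steps apart, then the family is $\varepsilon^{1/(2j)^d}$-rare, by extracting such a subset from $\cT$.

Two sites of a lattice $\Z^{d'}$ are \emph{$*$-adjacent} if they are at distance $1$ for the supremum norm, which we also use for lattice diameters. Paths and connected sets refer to nearest neighbours. Fix $\kappa=\kappa(d)\ge1$ such that, in $\Z^d$ and $\Z^{d+1}$, at most $\kappa^j$ $*$-connected sets of $j$ sites contain a given site. The next lemma is proved in Section \ref{sec:annex}.

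\begin{lemma}\label{lem:lattice}
Let $\cB$ be a box of $\Z^{d'}$ with $d'\ge2$, and let $X\subset\cB$. All paths are taken in $\cB$.
\begin{enumerate}
\item[(a)] If $X$ separates two sites $u,u'\notin X$, then one of its $*$-components $Y$ separates them. If $\cB$ is a cube, $Y$ is at distance at most $|Y|$ from $u$ or from $u'$.
\item[(b)] Suppose that each side of $\cB$ has at least $2m$ sites and each $*$-component of $X$ has fewer than $m$ sites. Then any two connected subsets of $\cB$ of diameter at least $m$ are joined by a path avoiding $X$.
\end{enumerate}
\end{lemma}

\subsection{Bound for the bad cells}
Let $r$ be an even integer such that $R:=r^2\ge20(dr+b)$, and let $L$ be a large multiple of $R$. The \emph{cells} are the cubes $Ru+[0,R]^d$ with $u\in\Z^d$. Consider a set $\eta$ of legs of finite energy, so that its starting points are at mutual distance at least $a$. For a cell $Q$ and a starting point $x$, let
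\[
\Gamma_Q(x)=\inf\sum_{i=1}^j\big(|x_i-x_{i-1}|-a\big),
\]
the infimum being over the chains of starting points $x=x_0,\dots,x_j$, with $j\ge0$, with distinct terms and with $x_j\notin6Q$. This quantity measures how far $x$ can be pushed without disturbing the outside of $6Q$.

\begin{definition}
The cell $Q$ is \emph{good} for $\eta$ if the following conditions hold, and \emph{bad} otherwise.
\begin{enumerate}
\item[(G1)] Every leg meeting $9Q$ has diameter at most $r$.
\item[(G2)] Every cube in $9Q$ with side $r$ and integer vertices is met by a leg.
\item[(G3)] $\Gamma_Q(x)\ge8dr$ for every starting point $x\in4Q$.
\item[(G4)] At most $M$ legs start in $10Q$, no two of them start at a distance belonging to $[a,a+1/M]$, and each of them stays within $1/(8M)$ of its starting point during $[0,s]$.
\end{enumerate}
A \emph{site} is a pair $(Q,k)$ made of a cell and a slab. It is good if $Q$ is good for $\eta_k$.
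\end{definition}

By (G1) and (G2), if $Q$ is good then
\begin{equation}\label{eq:dense}
\text{every point of $3Q$ is within distance $2dr$ of a starting point.}
\end{equation}
In particular the interior of $Q$ contains a starting point.

\begin{lemma}\label{lem:cells}
For every $\varepsilon>0$ there are $r$, $M\ge2/(a'-a)$ and $s\in(0,1)$, independent of $\beta$ and $L$, such that the bad sites are $\varepsilon$-rare for $P$.
\end{lemma}

\begin{proof}
By \eqref{eq:chess}, it is enough to prove that the bad cells are $\varepsilon$-rare for $[\,\cdot\,]$. Let $\cT$ be a set of cells whose cubes $11Q$ are disjoint, and let $A_i$ be the event that (G$i$) fails for all of them. By the two facts above, it suffices to obtain $[A_i]\le(\varepsilon')^{|\cT|}$ with $\varepsilon'$ arbitrarily small. For $i\le3$ we do so by taking $r$ large. We then choose $M$ and $s$.

\emph{Condition (G1).} On $A_1$, select in each $9Q$ a unit cube met by a leg of diameter larger than $r$. There are at most $(9R)^{d|\cT|}$ possibilities for the set $S$ of selected cubes. For a leg $\gamma$, let $s_0=0$ and let $s_{i+1}$ be the first time after $s_i$ at which $\gamma$ is at distance $r/2$ from $\gamma(s_i)$. Let $\Theta(\gamma)$ be the largest $i$ with $s_i\le\tau$. The leg is covered by $\Theta+1$ balls of radius $r/2$. If its diameter exceeds $r$, then $\Theta\ge1$ and it meets at most $\Theta+1\le2\Theta$ cubes of $S$. Hence $\sum_{\gamma\in\eta_S}\Theta(\gamma)\ge|S|/2$.

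By the strong Markov property, a Brownian motion has $\Theta\ge i$ with probability at most $(Ce^{-cr^2})^i$. For large $r$, \eqref{eq:nu} and the Cauchy-Schwarz inequality give $\int\1_{\gamma\text{ meets }S}\,e^{4r\Theta}d\nu\le C|S|$. Proposition \ref{prop:ruelle} for $F=\exp(r\sum_{\gamma\in\eta_S}\Theta(\gamma))$ then yields
\[
[A_1]\le\big((9R)^de^{C-r/2}\big)^{|\cT|}.
\]

\emph{Condition (G2).} Select a cube of side $r$ in each $9Q$, in one of at most $(9R)^{d|\cT|}$ ways, and let $A$ be the event that no leg meets these cubes. By \eqref{eq:dissem}, $[A]^n$ is the probability that no line ever meets them. Choose $\ell_0$ so that the lowest Dirichlet eigenvalue of $-\Delta/2$ in a cube of side $\ell_0$ is at most $\underline\mu/2$. For large $r$, each selected cube contains at least $cr^d$ cubes of side $\ell_0$, at distance larger than $b$ from each other and from its boundary. In each small cube we add one line of colour $1$, closed on itself and confined to that cube. These lines interact with nothing, and integrating over each of them multiplies the weight by at least $e^{\beta\mu-\beta\underline\mu/2}\ge e^{n\underline\mu/2}$. The resulting configurations have total weight at most $Z_L$. Thus $[A]^n\le e^{-c'nr^d|\cT|}$ and
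\[
[A_2]\le\big((9R)^de^{-c'r^d}\big)^{|\cT|}.
\]

\emph{Condition (G3).} For $g\in(0,1)$, call a unit cube \emph{tight} if it contains a starting point whose distance to some other starting point belongs to $[a,a+g]$. This event depends only on the starting points within distance $a+1$ of the cube, and its $\Pi$-probability is at most $Cg$. By independence under $\Pi$ and Proposition \ref{prop:ruelle}, the tight cubes are $\varepsilon_1(g)$-rare for $[\,\cdot\,]$, with $\varepsilon_1(g)\to0$ as $g\to0$.

Suppose that a chain violates (G3). The unit cubes met by its polygonal line contain a self-avoiding path of $R$ unit cubes which starts in $4Q$. At most $8dr/g$ steps of the chain are longer than $a+g$, and their total length is at most $8dr(1+a/g)$. So they meet at most $C(g)r$ unit cubes, which is less than $R/2$ for large $r$. Every other cube of the path is within distance $a+1$ of a tight cube. Therefore at least $cR$ tight cubes lie within distance $a+1$ of the path, and they all lie in $9Q$. There are at most $C^R$ choices for the path and for this set of cubes. Here $c$ and $C$ do not depend on $g$. Fixing $g$ small and then taking $r$ large, we get
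\[
[A_3]\le\big(C^R\varepsilon_1(g)^{cR}\big)^{|\cT|}\le2^{-R|\cT|}.
\]

\emph{Condition (G4).} Now $r$ is fixed. Under $\Pi$, the failures of (G4) in the cells of $\cT$ are independent. Their probability $\varepsilon_2$ does not depend on $\tau$, and it is as small as we wish if $M$ is large and then $s$ is small. By Proposition \ref{prop:ruelle}, $[A_4]\le\big(e^{C(10R)^d}\varepsilon_2^{1/4}\big)^{|\cT|}$.
\end{proof}

We fix $r$, $M$ and $s$ once and for all, by applying Lemma \ref{lem:cells} with $\varepsilon=1/(e\kappa)$. As a good cell contains a starting point,
\begin{equation}\label{eq:lower}
\E[N]\ge\tfrac12(L/R)^d .
\end{equation}

\subsection{Local modification inside a protective layer}
Fix a site $(Q,k)$. Let $I=I(Q,k)$ be the set of lines whose leg in the slab $k$ is contained in $9Q$. These legs, and the edges $(k,\{i,j\})$ with $i,j\in I$, are called \emph{inner}. Let $\cG_{Q,k}$ be the $\sigma$-algebra generated by $N$, $\pi$, $I$, the positions of all the lines at the multiples of $\tau$, the legs which are not inner, and the states of the edges which are not inner.

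Let $\cC$ be a fixed set of labels. The site is \emph{mixed} if at time $k\tau$ the cube $3Q$ contains both a line of $\cC$ and a line outside $\cC$. Let $O_{Q,k}$ be the event that some inner edge between $\cC$ and its complement is open.

\begin{lemma}\label{lem:modif}
There is $c_0>0$, independent of $\beta$, $L$, $Q$, $k$ and $\cC$, such that
\[
P(O_{Q,k}\mid\cG_{Q,k})\ge c_0\,P\big((Q,k)\text{ is good and mixed}\mid\cG_{Q,k}\big).
\]
\end{lemma}

\begin{proof}
Fix the data generating $\cG_{Q,k}$ and assume that the right-hand side is positive. The set $I$ and the positions at time $k\tau$ then have all the properties that they have at a good mixed site. In particular $|I|\le M$.

Take independent Brownian bridges for the inner legs and, given these, open the inner edges independently with probabilities $1-e^{-w_e}$. The conditional law has, with respect to this measure, a density proportional to
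\begin{equation}\label{eq:cond}
\1_{\text{the inner legs lie in }9Q}\;e^{-V}\,q^{N_{cc}}\times(\text{weights of the edges which are not inner}).
\end{equation}
We construct a shift of the inner legs which depends only on the fixed data. As in Richthammer's deformations of hard discs \cite{Ric}, particles which nearly touch are shifted by nearly the same amount.

\emph{Step 1: a motion of the starting points.} Call the position of a line at time $k\tau$ red if the line is in $\cC$, and blue otherwise. Apply \eqref{eq:dense} along a segment of $3Q$ from a red point to a blue point. Some point of the segment is within $2dr$ of both colours. So there are a red $x^*$ and a blue $y^*$ in $4Q$ with $|x^*-y^*|\le4dr$. Let $\mathbf e$ be the unit vector from $x^*$ to $y^*$, and set
\[
\phi(x)=\min\big(|x^*-y^*|,\ \Gamma_Q(x)/2\big)\ \text{ for red }x,\qquad\phi(x)=0\ \text{ for blue }x .
\]
Then $\phi$ vanishes outside $6Q$, and $\phi(x^*)=|x^*-y^*|$ by (G3). For two distinct red points, $|\phi(x)-\phi(y)|\le(|x-y|-a)/2$.

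Move each starting point $x$ of an inner leg to $x+\lambda\phi(x)\mathbf e$, with $\lambda$ increasing from $0$. At $\lambda=0$ all mutual distances exceed $a+1/M$. Distances between points of the same colour remain at least $a+1/(2M)$ for $\lambda\le1$, and at $\lambda=1$ the point $x^*$ reaches $y^*$. So there is a first $\lambda^*\in(0,1)$ at which a red point and a blue point are at distance $a+1/M$. Let $e^*$ be the inner edge of one such pair. For $\lambda\le\lambda^*$ all distances are at least $a+1/(2M)$.

\emph{Step 2: the shift.} Let $\psi$ be the continuous function equal to $0$ on $\{0\}\cup[s,\tau]$, equal to $1$ on $[s/3,2s/3]$, and linear in between. Replace each inner leg $\gamma$ by $\gamma+\zeta_\gamma$, where
\[
\zeta_\gamma(t)=\lambda^*\psi(t)\,\phi(\gamma(0))\,\mathbf e .
\]
The endpoints are preserved. Suppose that the site is good before the shift. We have the following properties.
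\begin{itemize}
\item The legs which move lie in $7Q$ before and after the shift. By (G1), a leg of the slab which is not inner avoids $8Q$, so it does not interact with them. Hence the first and the last factor of \eqref{eq:cond} are unchanged.
\item During $[0,s]$, by (G4), the inner legs are at mutual distance at least $a+1/(4M)$, before and after the shift. Hence $V$ changes by at most $M^2\sup\{|v(x)|:|x|\ge a+1/(4M)\}$.
\item Whatever the states of the inner edges before and after, $N_{cc}$ changes by at most $M$.
\item The Cameron-Martin density $\prod_\gamma\exp\big(-\int\dot\zeta_\gamma\cdot d\gamma-\frac12\int|\dot\zeta_\gamma|^2dt\big)$ is bounded below by a positive constant. Indeed $|\dot\zeta_\gamma|\le12dr/s$, and each stochastic integral involves two increments of $\gamma$, of length at most $r$.
\item After the shift, the two legs of $e^*$ are at distance at most $a+2/M\le a'$ during $[s/3,2s/3]$. Hence $1-e^{-w_{e^*}}\ge1-e^{-w_0s/3}$.
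\end{itemize}
By the change of variables, the shifted good configurations with $e^*$ open have at least a constant times the weight of the good configurations. They all belong to $O_{Q,k}$.
\end{proof}

\subsection{Merging of the clusters in a block}
Let $m\ge12$ be an integer, and set
\[
\ell=m^5R,\qquad D=2m^3R,\qquad\beta_0=4m^2 .
\]
Let $L$ be a large multiple of $\ell$ and let $\beta\ge\beta_0$, so that $n\ge2m^2$. The \emph{blocks} are the cubes $\ell u+[0,\ell]^d$ with $u\in\Z^d$. For $0\le j<m$, the \emph{window} $j$ consists of the slabs $k$ with $2mj\le k<2m(j+1)$.

Fix a block $B$. For $0\le j\le m$ we define the following objects.
\begin{itemize}
\item $B_j$ is the cube $3B$ enlarged by $3D(m-j)$ on every side. Thus $3B=B_m\subset\dots\subset B_0\subset4B$.
\item $\cL_j$ is the set of lines which are in $B_j$ at time $0$.
\item The \emph{$j$-classes} are the components of $\cL_0$ for the open edges which join two lines of $\cL_0$ in a slab $k<2mj$. The number of $j$-classes meeting $\cL_j$ is $\cN_j$.
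\item $\Omega_j$ is the event that there is no $*$-connected set of $m$ bad sites $(Q,k)$ with $Q\subset7B$ and $0\le k<2mj$.
\end{itemize}
For $j<m$, let $\cF_j$ be the intersection of the $\sigma$-algebras $\cG_{Q,k}$ over $Q\subset7B$ and $k\ge2mj$. It increases with $j$. The sets $\cL_0,\dots,\cL_m$, the $j$-classes and the event $\Omega_j$ are $\cF_j$-measurable.

Let $\cB_j$ be the box of sites $(Q,k)$ such that $k$ is in the window $j$ and $Q$ is contained in $B_{j+1}$ enlarged by $D$ on every side.

\begin{lemma}\label{lem:mixed}
On $\Omega_{j+1}$ we have $I(Q,k)\subset\cL_j$ for every $(Q,k)\in\cB_j$. If moreover $\cL_{j+1}$ meets both $\cC$ and its complement, then some site of $\cB_j$ is good and mixed.
\end{lemma}

\begin{proof}
In this proof distances are for the supremum norm. A leg of diameter larger than $r$ makes bad every cell that it meets. So on $\Omega_{j+1}$, up to the end of the window $j$, a leg passing through a point of $6B$ stays within $mR$ of that point. There are at most $2m^2$ slabs. Hence a line which is at a point of $5B$ at the start of one of these slabs stays within $D$ of that point, from time $0$ to the end of the window. As $2D+4R\le3D$, the first claim follows.

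Take $i\in\cL_{j+1}\cap\cC$ and $i'\in\cL_{j+1}\setminus\cC$. Both lines stay within $D$ of $B_{j+1}$. The sites $(Q,k)\in\cB_j$ such that the leg of $i$ in the slab $k$ meets $Q$ form a connected set of diameter at least $2m-1$, and the same holds for $i'$. By Lemma \ref{lem:lattice}(b), these two sets are joined by a path of good sites of $\cB_j$.

Say that a line is \emph{present} at $(Q,k)$ if it is in $3Q$ at time $k\tau$. By (G1), $i$ is present at the first site of the path and $i'$ at the last one. Moreover, some line is present at any two consecutive sites $(Q,k)$ and $(Q',k')$. Indeed, if $k\le k'$, by \eqref{eq:dense} there is a line in $Q$ at time $k\tau$, and by (G1) it is in $3Q'$ at time $k'\tau$. So one site of the path is mixed.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $Y_j=\cN_j\,\1_{\cN_j\ge2}\,\1_{\Omega_j}$. There is $c_1>0$, independent of $m$, $\beta$ and $L$, such that
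\[
\E[Y_{j+1}\mid\cF_j]\le(1-c_1)\,Y_j\qquad\text{for }0\le j<m .
\]
\end{lemma}

\begin{proof}
Let $\cN'$ be the number of $j$-classes meeting $\cL_{j+1}$. Then $\cN_{j+1}\le\cN'\le\cN_j$, so we may work on the $\cF_j$-measurable event $\Omega_j\cap\{\cN'\ge2\}$.

Fix a set $\cC$ of labels. Let $A\in\cF_j$ be an event on which $\cN'\ge2$ and $\cC$ is one of these $\cN'$ classes. A \emph{merging edge} is an edge of the window $j$ between $\cC$ and $\cL_j\setminus\cC$. Let $O$ be the event that some merging edge is open, in which case we say that $\cC$ \emph{merges}. For $u=(Q,k)\in\cB_j$, let $H_u\in\cG_u$ be the event that $I(u)\subset\cL_j$ and that all the merging edges which are not inner for $u$ are closed. By Lemmas \ref{lem:mixed} and \ref{lem:modif},
\begin{align*}
P(A\cap\Omega_{j+1}\cap O^c)&\le\sum_{u\in\cB_j}P\big(A\cap H_u\cap\{u\text{ is good and mixed}\}\big)\\
&\le c_0^{-1}\sum_{u\in\cB_j}P(A\cap H_u\cap O_u).
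\end{align*}
On $H_u\cap O_u$ there is an open merging edge, and every open merging edge is inner for $u$. An edge is inner for at most $10^d$ sites. So the last sum is at most $10^dP(A\cap O)$, whatever the size of $\cB_j$. Since $P(A\cap O)\le P(A)-P(A\cap\Omega_{j+1}\cap O^c)$, we obtain
\begin{equation}\label{eq:nomerge}
P(A\cap\Omega_{j+1}\cap O^c)\le(1-3c_1)P(A),\qquad\text{where }3c_1=\frac{c_0}{c_0+10^d}.
\end{equation}

Let $X$ be the number of the $\cN'$ classes which do not merge. By \eqref{eq:nomerge}, $\E[X\1_{\Omega_{j+1}}\mid\cF_j]\le(1-3c_1)\cN_j$. Each of the other $\cN'-X$ classes gets joined to another $j$-class meeting $\cL_j$. Therefore $\cN_{j+1}\le\cN_j-(\cN'-X)/2$. Averaging this bound and the bound $\cN_{j+1}\le\cN'$ with weights $2/3$ and $1/3$, we find
\[
\cN_{j+1}\le\tfrac23\cN_j+\tfrac13X ,
\]
and the lemma follows.
\end{proof}

\subsection{Construction of the dependent family $(\xi_B)$}
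Let $\xi_B=1$ if some line starts in $B$ and all the lines starting in $3B$ belong to the same cluster. Let $\xi_B=0$ otherwise. We show that the events $\{\xi_B=0\}$ are $\varepsilon(m)$-rare for $P$, with $\varepsilon(m)\to0$ as $m\to\infty$, uniformly in $\beta\ge4m^2$ and in $L$.

On $\Omega_m$, some site $(Q,0)$ with $Q\subset B$ is good, and so some line starts in $B$. Hence $\xi_B=0$ implies one of the three events
\[
\Omega_m^c,\qquad\{|\cL_0|>\ell^{d+1}\},\qquad F_B=\{Y_m>0,\ |\cL_0|\le\ell^{d+1}\}.
\]
It is enough to treat each of them for a set $\cT$ of blocks whose cubes $8B$ are disjoint. The bad sites are $1/(e\kappa)$-rare, so the first event occurs for all the blocks of $\cT$ with probability at most $\big(2m^2(7m^5)^de^{-m}\big)^{|\cT|}$. By \eqref{eq:expN}, the corresponding probability for the second event is at most $\exp\big((C\ell^d-\ell^{d+1})|\cT|\big)$.

For the third event, Lemma \ref{lem:merge} and $Y_0\le|\cL_0|$ give
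\[
P(F_B\mid\cF_0)\le\ell^{d+1}(1-c_1)^m .
\]
Let $B'$ be another block of $\cT$. On its event $\Omega_m$, the lines starting in $4B'$ stay in $5B'$ during all the windows. So $F_{B'}$ is determined by the positions at the multiples of $\tau$, the legs meeting $8B'$, and the edges between these legs. None of these legs or edges is inner for a site $(Q,k)$ with $Q\subset7B$. Thus $F_{B'}$ belongs to the $\sigma$-algebra $\cF_0$ of the block $B$. By induction on $|\cT|$,
\[
P\Big(\bigcap_{B\in\cT}F_B\Big)\le\big((m^5R)^{d+1}(1-c_1)^m\big)^{|\cT|}.
\]
Since $R$ and $c_1$ do not depend on $m$, our claim is proved.

View the blocks as the sites of a cube of $\Z^d$, and write $B\leftrightarrow B'$ if they are joined by a path of blocks with $\xi=1$, endpoints included. In that case all the lines starting in $B\cup B'$ are in the same cluster. By Lemma \ref{lem:lattice}(a), for all $B$ and $B'$,
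\[
P(B\not\leftrightarrow B')\le2\varepsilon(m)+2\sum_{j\ge1}(2j+1)^d\big(\kappa\,\varepsilon(m)\big)^j=:\varepsilon'(m),
\]
and $\varepsilon'(m)\to0$. By \eqref{eq:expN} for one unit cube and Minkowski's inequality, $\E[N_B^2]^{1/2}\le C\ell^d$ with $C$ independent of $m$. Fixing $B'$, we get
\[
\E[N-N_{\max}]\le\sum_B\E\big[N_B\1_{B\not\leftrightarrow B'}\big]\le C\sqrt{\varepsilon'(m)}\;L^d .
\]
Set $\rho_0=1/(4R^d)$ and choose $m$ such that $C\sqrt{\varepsilon'(m)}\le\min(\alpha,\rho_0)$. Together with \eqref{eq:lower}, this gives both inequalities of Theorem \ref{thm:perco}.\qed

\section{Annex}\label{sec:annex}
\subsection{Proof of Lemma \ref{lem:lattice}}
We use twice the following remark. If every side of a box $\cB'\subset\cB$ is shorter than the corresponding side of $\cB$, then $\cB\setminus\cB'$ is connected, because $d'\ge2$.

(a) We follow the parity argument of Tim\'ar \cite{Timar}. Let $A$ be the component of $u$ in $\cB\setminus X$. Every lattice edge leaving $A$ ends in a $*$-component $Y$ of $X$. Let $E_Y$ be the set of those ending in $Y$. An elementary square contains an even number of edges leaving $A$ and meets at most one $Y$. So it contains an even number of edges of each $E_Y$. The squares generate the cycles of $\cB$ modulo $2$, so all the paths from $u$ to $u'$ use the same number of edges of $E_Y$ modulo $2$. The sum over $Y$ of these numbers is odd. Hence some $Y$ is met by all the paths.

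Let $\cB$ be a cube. If $|Y|$ is at least its side, the bound on the distance is trivial. Otherwise, by the remark, the smallest box containing $Y$ contains $u$ or $u'$.

(b) For a $*$-component $Y$, the outside of the smallest box containing $Y$ lies in one component of $\cB\setminus Y$. Let $\widehat Y\supset Y$ be the complement of this component in $\cB$. It has diameter less than $m$. By (a), two sites lying in no $\widehat Y$ are joined by a path avoiding $X$. So it suffices to find such a site in every connected set $A$ of diameter at least $m$.

We may assume that $A$ meets some $\widehat Y$, and we take one of maximal cardinality. Then $A$ contains a site $u\notin\widehat Y$ adjacent to $\widehat Y$, and hence to $Y$. Suppose that $u\in\widehat{Y'}$ for another $*$-component $Y'$. The sites of $\cB$ at distance at most $1$ from $Y$ form a connected set which contains $u$ and avoids $Y'$. So $Y\subset\widehat{Y'}$. The set $\cB\setminus\widehat{Y'}$ is then connected, avoids $Y$, and is too large to be contained in $\widehat Y$. It is therefore disjoint from $\widehat Y$. Thus $\widehat Y\cup\{u\}\subset\widehat{Y'}$, which contradicts the maximality.\qed

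\subsection{Proof of Corollary \ref{cor:density}}
Let $\bar p(\mu)=p(\beta,(\mu,\dots,\mu))$, a non-negative convex function. We first find $0<\underline\mu<\overline\mu$, independent of $\beta$, such that its one-sided derivatives satisfy $\bar p'_+(\underline\mu)<\rho<\bar p'_-(\overline\mu)$ for large $\beta$.

Take a periodic set of points with density $\rho'>\rho$ and mutual distances larger than $a$. Confining one particle of colour $1$ to a small ball around each point gives $\bar p(\mu)\ge\rho'(\mu-C)$. By \eqref{eq:Z}, $\bar p(0)\le C$. Convexity then provides $\overline\mu$.

For an upper bound on $\bar p$, replace $w$ by $0$, and $v$ by a smaller potential equal to a positive constant on a small ball and to $0$ elsewhere. Use Neumann bracketing with cubes of side $\ell_1$, where $\ell_1^d>2/\rho$, and let $E_N$ be the ground state energy of $N$ particles in one cube. The partition function of one cube is finite, since the interaction there is at least $cN^2-CN$. Therefore
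\[
\limsup_{\beta\to\infty}\bar p(\mu)\le\ell_1^{-d}\sup_N(\mu N-E_N).
\]
We have $E_0=E_1=0$ and $E_2>0$. Dropping interactions gives $E_N\ge\lfloor N/2\rfloor E_2\ge NE_2/3$ for $N\ge2$. So the supremum equals $\mu$ for $0<\mu\le E_2/3$. With $\underline\mu=E_2/6$ we get $\bar p'_+(\underline\mu)\le\bar p(2\underline\mu)/\underline\mu<\rho$ for large $\beta$.

For such $\beta$ there is $\mu\in(\underline\mu,\overline\mu)$ with $\bar p'_-(\mu)\le\rho\le\bar p'_+(\mu)$. Apply Theorem \ref{thm:sep} at values $\mu'$ tending to $\mu$ from below and from above. Limits of subgradients are subgradients, so we obtain at $\mu$ two families of vectors as in that theorem, with total densities $\bar p'_-(\mu)$ and $\bar p'_+(\mu)$. A convex combination of them has total density $\rho$.\qed

\end{document}
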